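\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{Remark}{section}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title[Shrinking Solitons with Berger Asymptotic Cone]{On Uniqueness of Shrinking Ricci Solitons with Berger Asymptotic Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete gradient shrinking Ricci soliton of dimension $2n\geq 6$, asymptotic along an end to the cone over a Berger metric on $S^{2n-1}$, is the Gaussian soliton or the K\"ahler soliton of Feldman, Ilmanen and Knopf. No symmetry, curvature or K\"ahler condition is imposed on the soliton, and there is a corresponding result with the sphere replaced by any Sasaki--Einstein manifold. In particular, in dimensions not divisible by four we determine all complete shrinking solitons asymptotic to a cone over a homogeneous sphere. We also show that for $n\geq 3$, a complete simply connected shrinking soliton with $\mathrm{SU}(n)$ principal orbits $S^{2n-1}/\mathbb{Z}_k$, compact or not, is Einstein, K\"ahler or a cylinder.
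\end{abstract}

\maketitle

\section{Introduction}

Shrinking Ricci solitons are the basic models for singularities of the Ricci flow. By a \emph{shrinker} we mean a connected Riemannian manifold $(M,g)$ with a function $f$ such that
\begin{align*}
\Ric_g+\nabla^2f=g .
\end{align*}
We are concerned with the question of which cones occur at infinity of a complete shrinker (see Definition \ref{defn_AC}), and with the related question of whether unitary symmetry forces a shrinker to be K\"ahler or Einstein.

Koiso \cite{Koiso} and Cao \cite{Cao} found $\mathrm{U}(n)$-invariant K\"ahler shrinkers on $\mathbb{CP}^1$-bundles over $\mathbb{CP}^{n-1}$. Feldman, Ilmanen and Knopf \cite{FIK} found noncompact ones on $\mathcal{O}(-k)\to\mathbb{CP}^{n-1}$ for $0<k<n$. These are asymptotic to cones over Berger metrics on $S^{2n-1}/\mathbb{Z}_k$, and they were generalized to other K\"ahler--Einstein bases in \cite{DW}\cite{Yang}. Kotschwar and Wang \cite{KW1} proved that the asymptotic cone determines the end of a shrinker. This reduces the classification of asymptotically conical shrinkers to the problem of finding the cones which occur, see \cite{KW2}. They solved that problem for cones over round spheres, where only the flat cone occurs, using Kotschwar's classification of rotationally symmetric shrinkers \cite{K1}. Kotschwar \cite{K2} also proved that a K\"ahler cone forces the shrinker to be K\"ahler. But Berger metrics depend on two parameters, and the K\"ahler condition on the cone singles out only a curve of them.

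The search for non-K\"ahler shrinkers of cohomogeneity one was begun by Dancer, Hall and Wang \cite{DHW}, and symmetry alone does not give rigidity. Angenent and Knopf \cite{AK2} found non-K\"ahler shrinkers asymptotic to cones over products of spheres, and Buttsworth and Wood \cite{BW} recently found a compact non-K\"ahler shrinker. There are also non-K\"ahler $\mathrm{U}(n)$-invariant steady and expanding solitons, see \cite{Appleton1}\cite{Wink}\cite{Donovan}. In dimension four, the noncompact $\mathrm{U}(2)$-invariant shrinkers have just been classified by Dung, Ribeiro Jr.\ and Tran, see \cite{CK} and the account in \cite{DengWang}. To our knowledge, both questions above were open for Berger metrics in every dimension $2n\geq6$.

Let $\Sigma$ be a closed connected Sasaki--Einstein manifold of dimension $2n-1$. Write its metric as $\sigma^2+g^T$, with $\sigma$ the contact form and $g^T$ the transverse metric. We call
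\begin{align*}
\hat g=\hat a^2\sigma^2+\hat b^2g^T,\qquad \hat a,\,\hat b>0,
\end{align*}
a \emph{Berger metric} on $\Sigma$. On the unit sphere these are the usual Berger metrics. The main theorem of the paper is the following.

\begin{thm}\label{thm_main}
Let $n\geq 3$, and let $(M^{2n},g,f)$ be a complete shrinker which is asymptotic along some end to the cone over a Berger metric $\hat g$ on $\Sigma$. Then one of the following holds.
\begin{enumerate}
\item $(M,g)$ is the Euclidean space.
\item The Reeb flow of $\Sigma$ is a free circle action, of period $2\pi/k$ with $0<k<n$, and $(M,g)$ is isometric to the K\"ahler shrinker of \cite{FIK}\cite{DW}\cite{Yang} on the associated line bundle over $\Sigma/S^1$. Moreover $\hat g=F^{-2}\sigma^2+F^{-1}g^T$, where $F$ is the unique positive root of
\begin{align*}
\int_{2(n-k)}^{\infty}s^{n-1}(2n-s)\,e^{-Fs/2}\,ds=0 .
\end{align*}
\end{enumerate}
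\end{thm}

Thus exactly two Berger metrics on $S^{2n-1}$ occur as cross-sections, and none occurs on a non-regular $\Sigma$. Together with the classification of homogeneous metrics on spheres \cite{Ziller}, this gives

\begin{cor}\label{cor_sphere}
Let $d\geq3$ be not divisible by $4$. A complete shrinker of dimension $d$ which is asymptotic along some end to the cone over a homogeneous metric on $S^{d-1}$ is either the Gaussian soliton or, for $d=2n$, the Feldman--Ilmanen--Knopf soliton on $\mathcal{O}(-1)\to\mathbb{CP}^{n-1}$.
\end{cor}

The proof also applies to compact shrinkers, and to ends with no prescribed asymptotics.

\begin{thm}\label{thm_ansatz}
Let $n\geq3$ and let $(M^{2n},g,f)$ be a complete shrinker. Assume that, after removing at most two compact submanifolds of codimension at least two, $M$ becomes $I\times\Sigma$ for an open interval $I$, with
\begin{align}\label{equn_metric}
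g=dt^2+a(t)^2\sigma^2+b(t)^2g^T,\qquad f=f(t).
\end{align}
Then $(M,g)$ is Einstein, or K\"ahler, or a cylinder $\mathbb{R}\times\Sigma$.
\end{thm}

\begin{cor}\label{cor_unitary}
Let $n\geq3$. A complete simply connected shrinker of dimension $2n$, on which $\mathrm{SU}(n)$ acts isometrically with principal orbits $S^{2n-1}/\mathbb{Z}_k$, is an Einstein manifold, the Gaussian soliton, the round cylinder $\mathbb{R}\times S^{2n-1}$, a Koiso--Cao soliton, or a Feldman--Ilmanen--Knopf soliton.
\end{cor}

The Einstein metrics of the form \eqref{equn_metric} are known explicitly, see \cite{BB}\cite{PP}.

The plan of the proof comes from G. Li's uniqueness theorem \cite{Li} for non-positively curved conformally compact Einstein metrics with a Berger conformal infinity. Following an idea of X. Wang, Li extends the symmetry at infinity to the whole manifold. He follows the orbits inward to a center, and obtains a boundary value problem for ordinary differential equations along one geodesic. He then shows that the ratio of the two Berger coefficients is monotone, and concludes by integrating against weights adapted to the singular endpoints.

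We carry out this plan for shrinkers. The theorem of \cite{KW1} replaces the curvature assumption in the extension step, see Proposition \ref{prop_extension}, and the center becomes the focal set of the Berger hypersurfaces, see Lemma \ref{lem_focal}. The ratio $a/b$ is again monotone, now with at most one turning point, see Lemma \ref{lem_monotone}. The last step has to be different, because most cones have no complete filling and so there is no second solution to compare with. We use instead a normalized difference $G$ of two Ricci eigenvalues, which vanishes exactly on the K\"ahler and the Einstein solutions. When $a=b$ it is the pinching quantity of Angenent and Knopf \cite{AK1}. We show that $G$ satisfies a linear homogeneous equation of second order, see Lemma \ref{lem_G}. The potential of this equation has no evident sign. The main new ingredients are an a priori inequality for global solutions, Lemma \ref{lem_Y}, and an explicit function built from it which corrects the potential to a positive one, Lemma \ref{lem_E}. This last lemma requires $n\geq3$. Homogeneous metrics on $S^{4j-1}$ which are not Berger metrics are not treated here.

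\section{A Focal Point Discussion}

Throughout the paper $m=n-1\geq2$. Let $X$ be the Reeb field of $\Sigma$ and $\omega^T$ the transverse K\"ahler form, so that $d\sigma=2\omega^T$ and $\Ric(g^T)=2n\,g^T$. For the metric \eqref{equn_metric} denote
\begin{align*}
\alpha=\frac{a'}{a},\quad \beta=\frac{b'}{b},\quad p=\frac1b,\quad q=\frac{a}{b^2},\quad Q=\frac ab,\quad \mu=ab^{2m}e^{-f},
\end{align*}
and $\xi=\mu'/\mu=\alpha+2m\beta-f'$. By O'Neill's formulae, the Ricci eigenvalues of a level set of $t$ are $2mq^2$ on $X$ and $2np^2-2q^2$ on $\ker\sigma$. The mixed components of the soliton equation vanish, since $X$ is a Killing field of constant length on each level set. Hence the soliton equation is equivalent to the system (compare \cite{DHW})
\begin{align}
\label{equn_ODE1}\alpha'+\xi\alpha&=2mq^2-1,\\
\label{equn_ODE2}\beta'+\xi\beta&=2np^2-2q^2-1,\\
\label{equn_ODE3}\xi'&=-\alpha^2-2m\beta^2-1.
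\end{align}
Its solutions are analytic in $t$, and it is invariant under the reflection $t\mapsto-t$.

\begin{defn}
Let $(a,b,f)$ be a solution on $I$ which extends smoothly to a finite endpoint $t_0$ of $I$. Denote $s=|t-t_0|$, and assume $f'=O(s)$. We call $t_0$ a \emph{bolt} of slope $k>0$ if
\begin{align}\label{equn_bolt}
a=ks+O(s^3),\qquad b=b_0+O(s^2),\qquad b_0>0,
\end{align}
and a \emph{nut} if
\begin{align}\label{equn_nut}
a=s+O(s^3),\qquad b=s+O(s^3).
\end{align}
\end{defn}

In the next two lemmas $(M,g)$ is a complete Riemannian manifold and $(a,b,f)$ is a solution on $I$. We are given a smooth map $\Phi:\mathbb{R}\times\Sigma\to M$ whose $t$-lines are unit speed geodesics, and whose restriction to $I\times\Sigma$ is a local isometry for the metric \eqref{equn_metric}.

\begin{lem}\label{lem_focal}
The functions $a,b,f$ extend smoothly to any finite endpoint $t_0$ of $I$. If $a(t_0)b(t_0)=0$, then $t_0$ is a bolt or a nut.
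\end{lem}
\begin{proof}
We may assume that $t_0=0$ is the left endpoint. Fix a $t$-line and a $g^T$-unit vector $v\in\ker\sigma$. For $t\in I$ the Jacobi fields $d\Phi(X)$ and $d\Phi(v)$ are equal to $ae_1$ and $be_2$, with $e_1,e_2$ parallel unit fields. Therefore $a$ and $b$ extend smoothly, and $a''=-K_1a$, $b''=-K_2b$ with $K_1,K_2$ smooth up to $t=0$. In particular a zero of $a$ or $b$ at $t=0$ is simple, and the second derivative vanishes there. Since $f''=1-\Ric(\partial_t,\partial_t)$, the function $f$ also extends smoothly. We write \eqref{equn_ODE1} and \eqref{equn_ODE2} as
\begin{align*}
-K_1+\alpha(2m\beta-f')&=2mq^2-1,\\
-K_2+\beta(\alpha+(2m-1)\beta-f')&=2np^2-2q^2-1.
\end{align*}

Assume $a(0)=0$ and $b(0)>0$. Then $\alpha=t^{-1}+O(t)$. The second equation gives $b'(0)=0$, and the first one then gives $f'(0)=0$. This is a bolt.

Assume $b(0)=0$, so that $b=b_1t+O(t^3)$. If $a(0)>0$, the left side of the first equation is $O(t^{-1})$ and the right side is of order $t^{-4}$, which is impossible. Hence $a=a_1t+O(t^3)$. The terms of order $t^{-2}$ in the two equations give $a_1=b_1^2$ and $b_1=1$. The terms of order $t^{-1}$ give $f'(0)=0$. This is a nut.
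\end{proof}

\begin{lem}\label{lem_bolt}
Assume that the left endpoint $0$ of $I$ is a bolt of slope $k$, and that $\Phi$ is injective on one level set $\{t_1\}\times\Sigma$. Then the Reeb flow is a free circle action of period $2\pi/k$. Moreover $\Phi$ induces a smooth local diffeomorphism to $M$ from the disc bundle obtained from $(\{0\}\cup I)\times\Sigma$ by collapsing the Reeb circles at $t=0$.
\end{lem}
\begin{proof}
The map $\Phi_0=\Phi(0,\cdot)$ has constant rank $2m$, and $X$ spans the kernel of its differential. So along a Reeb orbit, both the point $\Phi_0$ and the image of $d\Phi_0$ are constant. The unit vector $\partial_t\Phi(0,\cdot)$ lies in the two-plane orthogonal to this image. Its derivative along $X$ is $a'(0)e_1$, so it turns in that plane with constant speed $k$. After time $2\pi/k$ we return to the same geodesic of $M$, and therefore to the same point of $\Sigma$ by injectivity. The orbit cannot close earlier.

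It follows that $\Phi_0$ induces an immersion of $\Sigma/S^1$ whose unit normal bundle is $\Sigma$, and that $\Phi$ is the normal exponential map of this immersion.
\end{proof}

\section{Extension of The Berger Structure on Asymptotically Conical Shrinkers}

\begin{defn}\label{defn_AC}
Following \cite{KW1}, we say that $(M,g)$ is asymptotic along an end $V$ to the cone $g_c=dr^2+r^2\hat g$ over $(\Sigma,\hat g)$ if there is a diffeomorphism $\Psi:(r_0,\infty)\times\Sigma\to V$ such that $\lambda^{-2}\rho_\lambda^*\Psi^*g\to g_c$ in $C^2_{loc}$ as $\lambda\to\infty$. Here $\rho_\lambda(r,y)=(\lambda r,y)$.
\end{defn}

\begin{thm}\label{thm_KW}
(Kotschwar--Wang, \cite{KW1}) If two shrinkers, not necessarily complete, are asymptotic to the same cone along some ends, then they are isometric on neighborhoods of infinity of those ends.
\end{thm}

For a homogeneous $\Sigma$ this theorem extends the Killing fields of the cone to the end, see \cite{KW2}. A general $\Sigma$ has too few Killing fields, so we extend the form \eqref{equn_metric} of the metric itself. For round cross-sections this was done in \cite{KW1}.

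\begin{lem}\label{lem_end}
For any $\hat a,\hat b>0$, the system \eqref{equn_ODE1}--\eqref{equn_ODE3} has a solution for large $t$ such that
\begin{align*}
a=\hat at+O(t^{-1}),\qquad b=\hat bt+O(t^{-1}),\qquad f'=t+O(t^{-1}).
\end{align*}
The expansions of $a$ and $b$ can be differentiated twice.
\end{lem}
\begin{proof}
Denote $r=-\xi$, $x=r^{-2}$, $(y_1,y_2,y_3,y_4)=(r\alpha,r\beta,rp,rq)$ and $S=y_1^2+2my_2^2$. Then \eqref{equn_ODE3} reads $r'=1+xS$. Let a dot denote $r^{-1}\frac{d}{dt}$. Since $p'=-\beta p$ and $q'=(\alpha-2\beta)q$, the system becomes
\begin{align*}
\dot x&=-2x^2(1+xS),\\
\dot y_1&=y_1-1+x\,[\,2my_4^2+y_1(1+xS)\,],\\
\dot y_2&=y_2-1+x\,[\,2ny_3^2-2y_4^2+y_2(1+xS)\,],\\
\dot y_3&=xy_3(1+xS-y_2),\qquad \dot y_4=xy_4(1+xS+y_1-2y_2).
\end{align*}
All points with $x=0$, $y_1=y_2=1$ are equilibria. At such a point the linearization has the double eigenvalue $1$, and a three dimensional center space which is a graph over the variables $(x,y_3,y_4)$. Take a $C^4$ center manifold at the equilibrium with $y_3=1/\hat b$ and $y_4=\hat a/\hat b^2$. It contains the nearby equilibria, so it has the form $y_i=1+x\psi_i(x,y_3,y_4)$, $i=1,2$, with $\psi_i\in C^3$. On it, for $x>0$,
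\begin{align*}
\frac{dy_3}{dx}=-\frac{y_3(S-\psi_2)}{2(1+xS)},\qquad \frac{dy_4}{dx}=-\frac{y_4(S+\psi_1-2\psi_2)}{2(1+xS)}.
\end{align*}
These equations are regular at $x=0$. We solve them with initial values $1/\hat b$ and $\hat a/\hat b^2$, and obtain $y_1,\dots,y_4$ as $C^3$ functions of $x\in[0,\varepsilon)$. Define $t$ by $dt=dr/(1+xS)$, normalized so that $t=r+O(r^{-1})$. Then $a=ry_4/y_3^2$, $b=r/y_3$ and $f'=r+\alpha+2m\beta$ have the required properties.
\end{proof}

\begin{prop}\label{prop_extension}
Let $(M,g)$ be a complete shrinker, asymptotic along an end to the cone over $\hat g=\hat a^2\sigma^2+\hat b^2g^T$. Extend the solution of Lemma \ref{lem_end} to its maximal interval $I=(t_-,\infty)$. Then there is a smooth map $\Phi:\mathbb{R}\times\Sigma\to M$, whose $t$-lines are unit speed geodesics, which is a local isometry on $I\times\Sigma$ and is injective on $(T,\infty)\times\Sigma$ for $T$ large. If $t_-$ is finite, it is a bolt or a nut.
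\end{prop}
\begin{proof}
The solution of Lemma \ref{lem_end} defines a shrinker asymptotic to the same cone. By Theorem \ref{thm_KW}, for $T$ large there is an isometric embedding of $(T,\infty)\times\Sigma$ into $M$. Since $M$ is complete, we can extend it along the $t$-lines to a map $\Phi$ on $\mathbb{R}\times\Sigma$.

A shrinker is real analytic \cite{Ivey}. So the components of $\Phi^*g$, being inner products of Jacobi fields, are analytic in $t$. They agree with \eqref{equn_metric} for $t>T$, and hence for all $t\in I$. If $t_-$ is finite, then by Lemma \ref{lem_focal} the solution extends smoothly to $t_-$, and by maximality $a(t_-)b(t_-)=0$. The same lemma shows that $t_-$ is a bolt or a nut.
\end{proof}

\section{Shrinkers with Berger Level Sets}

We now state the boundary value problem. At an infinite end of $I$, say $t\to+\infty$, we require
\begin{align}\label{equn_infinity}
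\int^{\infty}|\Ric|^2\mu\,dt<\infty,\qquad \int_T^{2T}ab^{2m}\,dt\leq CT^{2n}\quad\text{for large }T.
\end{align}
The solutions of Lemma \ref{lem_end} satisfy \eqref{equn_infinity}. So does any infinite end of $I\times\Sigma$ when this is an open subset of a complete shrinker. Indeed, a complete shrinker satisfies $\int_M|\Ric|^2e^{-f}<\infty$ by Munteanu and Sesum \cite{MS}, and has at most Euclidean volume growth by Cao and Zhou \cite{CZ}.

\begin{defn}
A \emph{global solution} is a solution of \eqref{equn_ODE1}--\eqref{equn_ODE3} on $I$, with $a,b>0$, such that each end of $I$ is a bolt, a nut, or an infinite end satisfying \eqref{equn_infinity}.
\end{defn}

It is convenient to use scale invariant variables. Denote $D=q^{-1}\frac{d}{dt}$ and
\begin{align*}
z=\frac{\beta}{q},\quad \eta=\frac{\alpha-\beta}{q},\quad \phi=\frac{f'}{q},\quad \zeta=\phi-2mz,\quad \kappa=2n(Q^{-2}-1).
\end{align*}
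The reflection of $t$ changes the signs of $D,z,\eta,\phi,\zeta$ and preserves $\kappa$. We have
\begin{align*}
D\log b=z,\quad D\log Q=\eta,\quad D\log q=\eta-z,\quad D\log\mu=\eta+z-\zeta .
\end{align*}
The difference of \eqref{equn_ODE1} and \eqref{equn_ODE2}, and the definition of $\kappa$, give
\begin{align}\label{equn_etakappa}
D\eta=\eta(\zeta-2\eta)-\kappa,\qquad D\kappa=-2\eta(\kappa+2n).
\end{align}
If $z\equiv1$, that is $b'=a/b$, then the form $a\,dt\wedge\sigma+b^2\omega^T$ is closed and \eqref{equn_metric} is the K\"ahler metric of Calabi's ansatz. (The difference $b'-a/b$ is used in \cite{Appleton2} to measure the failure of the K\"ahler condition.) The case $z\equiv-1$ is the reflection of this one.

With $e_1=a^{-1}X$, we define $G$ by
\begin{align}\label{equn_defG}
2mq^2G=\Ric(e_1,e_1)-\Ric(\partial_t,\partial_t)=f''-\alpha f'.
\end{align}
Since $\Ric(\partial_t,\partial_t)=-\alpha'-\alpha^2-2m(\beta'+\beta^2)$ and $\Ric(e_1,e_1)=2mq^2-\alpha'-\alpha^2-2m\alpha\beta$, we get $q^2G=q^2+\beta'+\beta^2-\alpha\beta$. In the new variables, this identity and \eqref{equn_defG} become
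\begin{align}\label{equn_zphi}
Dz=G-(1-z^2),\qquad D\phi=2z\phi+2mG.
\end{align}
The function $G$ cancels in the derivative of $\zeta$:
\begin{align}\label{equn_zeta}
D\zeta=2z\phi+2m(1-z^2)=2z\zeta+2m(1+z^2).
\end{align}

\begin{lem}\label{lem_G}
Every solution of \eqref{equn_ODE1}--\eqref{equn_ODE3} satisfies
\begin{align}
\label{equn_G1}DG&=(\zeta-4\eta)G-(1-z^2)\phi,\\
\label{equn_G2}D^2G&=(\zeta+4z-4\eta)DG+VG,
\end{align}
where $V=4(\kappa-\eta\zeta+2\eta^2+4z\eta+2mz^2)$.
\end{lem}
\begin{proof}
By Hamilton's identity, $\Delta f-|\nabla f|^2+2f=f''+\xi f'+2f$ is constant. Differentiating it and using \eqref{equn_ODE3}, and rewriting \eqref{equn_ODE1}, we have
\begin{align*}
f'''+\xi f''=(\alpha^2+2m\beta^2-1)f',\qquad a''+\xi a'=(\alpha^2+2mq^2-1)a .
\end{align*}
Hence $(\mu(af''-a'f'))'=2m\mu af'(\beta^2-q^2)$. By \eqref{equn_defG}, this is
\begin{align}\label{equn_Wronskian}
(\mu aq^2G)'=\mu af'(\beta^2-q^2).
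\end{align}
Since $D\log(\mu aq^2)=4\eta-\zeta$, we obtain \eqref{equn_G1}.

Now differentiate \eqref{equn_G1}. By \eqref{equn_zphi} and \eqref{equn_zeta},
\begin{align*}
D^2G&=(\zeta-4\eta)DG+(D\zeta-4D\eta)G+2z\phi\,Dz-(1-z^2)(2z\phi+2mG)\\
&=(\zeta-4\eta)DG-4G\,D\eta+4z\phi\,Dz .
\end{align*}
On the other hand, \eqref{equn_zphi} and \eqref{equn_G1} give $\phi\,Dz=DG+(4\eta+2mz)G$. Substituting this and the expression \eqref{equn_etakappa} for $D\eta$ yields \eqref{equn_G2}.
\end{proof}

\section{Rigidity of The Solutions to The Boundary Value Problem}

In this section $(a,b,f)$ is a global solution. We first determine the behavior of the ratio $Q=a/b$. This is the counterpart of the monotonicity lemma in \cite{Li}.

\begin{lem}\label{lem_monotone}
Either $Q\equiv1$, or $Q<1$ on $I$. In the second case, after a reflection if necessary, the left end is a bolt and one of the following holds:
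\begin{enumerate}
\item[(A)] the right end is a nut or is infinite, and $\eta>0$ on $I$;
\item[(B)] the right end is a bolt, and $\eta$ has exactly one zero, where it changes from positive to negative.
\end{enumerate}
In all cases $Q$ has a positive lower bound near each infinite end, and $\int q\,dt$ diverges at each nut and at each infinite end.
\end{lem}
\begin{proof}
Let $J=\mu(\alpha-\beta)=\mu(\log Q)'$. By \eqref{equn_ODE1} and \eqref{equn_ODE2},
\begin{align}\label{equn_J}
J'=2n\mu p^2(Q^2-1).
\end{align}
At a nut, $Q\to1$ and $J\to0$. At a bolt $Q\to0$, and $J$ has a limit which is positive at a left end and negative at a right end.

At an infinite end, $|J|$ cannot stay above a constant $c_0>0$. Otherwise, by \eqref{equn_ODE3}, the function $w=-\log\mu$ would satisfy
\begin{align*}
w''\geq1+\tfrac12(\alpha-\beta)^2\geq1+\tfrac12c_0^2e^{2w}
\end{align*}
near that end, and would blow up in finite time.

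Suppose $Q(t_1)>1$. By reflection we may assume $J(t_1)\geq0$. By \eqref{equn_J}, both $J$ and $Q$ are then strictly increasing for $t>t_1$. This is impossible at each of the three kinds of right end. Therefore $Q\leq1$. If $Q(t_1)=1$ at an interior point, then $J(t_1)=0$, and $Q\equiv1$ by uniqueness for \eqref{equn_J}.

If $Q<1$, then $J$ is strictly decreasing. Its limit at a nut or at an infinite end is zero, so at least one end is a bolt. The alternatives (A) and (B) follow, since $\eta$ has the sign of $J$. In particular $Q$ is nondecreasing towards any infinite end.

At a nut $q\sim s^{-1}$. Near an infinite end, the lower bound for $Q$ and \eqref{equn_infinity} give $\int_T^{2T}b^{2n-1}dt\leq CT^{2n}$. By Jensen's inequality, $\int_T^{2T}q\,dt=\int_T^{2T}Qb^{-1}dt$ has a positive lower bound independent of $T$.
\end{proof}

We next prove the a priori inequality. Denote
\begin{align*}
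\theta=\frac{2m-1}{2m},\qquad Y=\kappa-\theta\eta\zeta .
\end{align*}
The function $Y$ is invariant under reflection. Where $\eta\neq0$, let $\gamma=\kappa/\eta$ and $e=Y/\eta=\gamma-\theta\zeta$. By \eqref{equn_etakappa},
\begin{align}\label{equn_gamma}
D\gamma=\gamma^2-\gamma\zeta-4n .
\end{align}
The constant $\theta$ is chosen so that $(1-\theta)\zeta^2+2z\zeta+2mz^2=\phi^2/(2m)$. Hence \eqref{equn_gamma} and \eqref{equn_zeta} give
\begin{align}\label{equn_e}
De=e^2+(2\theta-1)e\zeta-\frac{\theta}{2m}\phi^2-(6m+3).
\end{align}

\begin{lem}\label{lem_Y}
If $Q<1$, then $Y>0$ on $I$.
\end{lem}
\begin{proof}
We have $\kappa>0$, so $Y>0$ at a zero of $\eta$. By reflection it suffices to consider the interval $I_+$ on which $\eta>0$. Suppose $e(t_1)\leq0$ for some $t_1\in I_+$. By \eqref{equn_e}, $De<0$ wherever $e=0$. So $e<0$ at all later points of $I_+$. At such points $0<\gamma<\theta\zeta<\zeta$, and \eqref{equn_gamma} gives
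\begin{align*}
\gamma'<-4nq .
\end{align*}
In case (A) the integral of $q$ diverges at the right end, so $\gamma$ becomes negative. In case (B), $\gamma=\kappa/\eta$ tends to $+\infty$ at the zero of $\eta$, although it is decreasing. Both are impossible.
\end{proof}

We now introduce the weight for \eqref{equn_G2}. Let
\begin{align*}
\nu=e^{-f}Q^4b^{2m-4},\qquad\text{so that}\qquad D\log\nu=-(\zeta+4z-4\eta).
\end{align*}
For any smooth function $h$ on $I$, equation \eqref{equn_G2} gives
\begin{align}\label{equn_flux}
D\big[\nu G(DG-hG)\big]=\nu\big[(DG-hG)^2+EG^2\big],
\end{align}
where
\begin{align*}
E=V+(\zeta+4z-4\eta)h-h^2-Dh .
\end{align*}
If $Q\equiv1$ we take $h=0$. Then $\eta=\kappa=0$ and $E=8mz^2$. If $Q<1$ we take
\begin{align}\label{equn_h}
h=c\,\eta u,\qquad u=\frac{Y}{Y+\eta^2},\qquad c=\frac{4}{2m-1}.
\end{align}
By Lemma \ref{lem_Y}, $h$ is smooth and $0<u\leq1$.

\begin{lem}\label{lem_E}
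If $Q<1$ and $h$ is given by \eqref{equn_h}, then $E>0$ wherever $\eta\neq0$.
\end{lem}
\begin{proof}
Since $E$ is invariant under reflection, we may assume $\eta>0$. Then $e>0$, $u=e/(e+\eta)\in(0,1)$, and
\begin{align*}
D\eta=-\eta\Big(e-\frac{\zeta}{2m}+2\eta\Big),\qquad V=-4D\eta+16z\eta+8mz^2 .
\end{align*}
Using $c\theta=2/m$, we find
\begin{align*}
E+c\eta\,Du={}&8mz^2+(16+4cu)z\eta+(8-2cu-c^2u^2)\eta^2\\
&+(4+cu)\eta e-\frac2m(1-u)\eta\zeta .
\end{align*}
Denote $\tau=\frac{2m-3}{2m-1}=1-\frac c2$. Since $Du=(\eta De-eD\eta)/(e+\eta)^2$, equation \eqref{equn_e} gives
\begin{align*}
c\eta\,Du&=c(1-u)^2\Big[2e(e+\eta)+\frac{2m-3}{2m}e\zeta-\frac{\theta}{2m}\phi^2-(6m+3)\Big]\\
&=2cu\eta^2+\frac2m\tau u(1-u)\eta\zeta-\frac{(1-u)^2}{m^2}\phi^2-c(6m+3)(1-u)^2 .
\end{align*}
We subtract, substitute $\zeta=\phi-2mz$ and $e=\eta u/(1-u)$, and complete the squares in $z$ and $\phi$. The result is
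\begin{align*}
E={}&8m\Big(z+\frac{A\eta}{4m}\Big)^2+\Big(\frac{1-u}{m}\phi-(1+\tau u)\eta\Big)^2\\
&+c(6m+3)(1-u)^2+\Lambda\eta^2,
\end{align*}
where $A=4+cu+(1-u)(1+\tau u)=5+\frac c2u-\tau u^2$ and
\begin{align*}
\Lambda=8-4cu-c^2u^2+\frac{(4+cu)u}{1-u}-(1+\tau u)^2-\frac{A^2}{2m}.
\end{align*}

It remains to show that $\Lambda>0$. Since $0<A\leq5+\frac c2u$ and $\frac{u}{1-u}\geq u+u^2+u^3$,
\begin{align*}
\Lambda\geq7+(2-3c)u+\Big(3+2c-\frac54c^2\Big)u^2+(4+c)u^3-\frac{1}{2m}\Big(5+\frac c2u\Big)^2 .
\end{align*}
If $m\geq3$, then $c\leq\frac45$, and the right side is at least $7-\frac25-\frac16\left(\frac{27}{5}\right)^2>0$. If $m=2$, then $c=\frac43$, and the right side equals
\begin{align*}
\frac34-\frac{11}{3}u+\frac{10}{3}u^2+\frac{16}{3}u^3=\frac1{12}+6\Big(u-\frac13\Big)^2+\frac{16}{3}u\Big(u-\frac14\Big)^2>0 .
\end{align*}
This proves the lemma.
\end{proof}

\begin{thm}\label{thm_ODE}
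Let $n\geq3$. For a global solution, either $f$ is constant, or $z\equiv\pm1$, or $I=\mathbb{R}$ and $a=b$ is constant.
\end{thm}
\begin{proof}
Denote $\Pi=\nu G(DG-hG)$. By \eqref{equn_flux} and Lemma \ref{lem_E}, $\Pi$ is nondecreasing on $I$. We {\bf claim} that $\Pi\equiv0$. It suffices to show that $\lim\Pi\leq0$ at the right end, because reflection changes the sign of $\Pi$ and so gives $\lim\Pi\geq0$ at the left end. Note that $|h|\leq c|\eta|$.

Assume the end is a bolt. Then $q$ and $\mu$ are comparable to $s$, the functions $z$ and $\phi$ are bounded, and $\eta=O(s^{-2})$. The function $\mu aq^2G$ tends to zero by \eqref{equn_defG}, and the right side of \eqref{equn_Wronskian} is $O(s^5)$. Hence $G=O(s^2)$, and $DG=O(1)$ by \eqref{equn_G1}. Since $\nu=O(s^4)$, we get $\Pi\to0$.

Assume the end is a nut. Then $z,\eta,\phi$ are bounded, and $G=O(s^2)$ by \eqref{equn_defG}. Again $DG=O(1)$ by \eqref{equn_G1}. Since $\nu=O(s^{2m})$, we get $\Pi\to0$.

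Assume the end is infinite, and suppose $\Pi(t_1)>0$ for some $t_1$. For $t\geq t_1$ we then have $G\neq0$, and by \eqref{equn_flux},
\begin{align*}
\Pi'\geq q\nu(DG-hG)^2=\frac{q}{\nu G^2}\,\Pi^2 .
\end{align*}
Therefore $\int_{t_1}^\infty q(\nu G^2)^{-1}dt\leq1/\Pi(t_1)$. On the other hand,
\begin{align*}
q^{-1}\nu G^2=\mu Q^{-2}(q^2G)^2\leq C\mu|\Ric|^2
\end{align*}
by \eqref{equn_defG} and Lemma \ref{lem_monotone}, and this is integrable by \eqref{equn_infinity}. A positive function and its reciprocal cannot both be integrable on $(t_1,\infty)$. This proves the {\bf claim}.

By \eqref{equn_flux}, $EG^2\equiv0$. If $Q<1$, then $G\equiv0$ by Lemma \ref{lem_E}. If $Q\equiv1$, then $z^2G^2\equiv0$, so that $z\equiv0$ or $G\equiv0$ by analyticity. When $Q\equiv1$ and $z\equiv0$, the function $a=b$ is constant and $I$ has no finite endpoint. When $G\equiv0$, equation \eqref{equn_G1} gives $(1-z^2)\phi\equiv0$, so that $\phi\equiv0$ or $z\equiv\pm1$.
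\end{proof}

\begin{Remark}
The slopes of the bolts in Theorem \ref{thm_ODE} are arbitrary positive numbers. So the theorem also applies to solitons with orbifold or cone singularities along the bolts. For $n=2$ the function $\Lambda$ is negative near $u=0$, and the proof does not apply.
\end{Remark}

The K\"ahler solutions are found by the classical computation of \cite{Koiso}\cite{Cao}\cite{FIK}, which we recall.

\begin{lem}\label{lem_Kahler}
Consider a global solution with $z\equiv1$. Its left end is a nut or a bolt of slope $k<n$, and its right end is a bolt or is infinite. The solution is determined by the types and slopes of its ends, up to a translation of $t$ and a constant added to $f$.

Assume the right end is infinite. If the left end is a nut, then $a=b=s$. If it is a bolt of slope $k$, then $a/t\to F^{-1}$ and $b/t\to F^{-1/2}$, with $F$ as in Theorem \ref{thm_main}.
\end{lem}
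\begin{proof}
We have $b'=Q>0$, and $Q$ has a positive lower bound near an infinite end. So the left end is finite, the right end is not a nut, and $b\to\infty$ if the right end is infinite. By \eqref{equn_zphi}, $G\equiv0$, so that $F=f'/a$ is constant by \eqref{equn_defG}.

Consider $P=a^2$ as a function of $B=b^2\in(B_0,B_1)$. Then $B'=2a$ and $P_B=a'$, and \eqref{equn_ODE2} becomes $2P_B+(2m/B-F)P=2n-B$. That is,
\begin{align}\label{equn_Calabi}
\big(B^me^{-FB/2}P\big)_B=\tfrac12B^m(2n-B)e^{-FB/2}.
\end{align}
At a nut $B_0=0$. At a left bolt of slope $k$ we get $B_0=2(n-k)$, so that $k<n$. At a right bolt of slope $k$ we get $B_1=2(n+k)$. If $B_1=\infty$, then $F>0$, since otherwise \eqref{equn_Calabi} makes $P$ negative; recall also that $P\leq B$. In every case it follows that
\begin{align*}
\int_{B_0}^{B_1}B^m(2n-B)\,e^{F(2n-B)/2}\,dB=0 .
\end{align*}
The integral is strictly increasing in $F$. So $B_0$ and $B_1$ determine $F$, and then $P$.

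If $B_0=0$ and $B_1=\infty$, the solution is $F=1$, $P=B$. Whenever $B_1=\infty$, equation \eqref{equn_Calabi} gives $Q^2=P/B\to1/F$. Since $b'=Q$ and $a=Qb$, this gives the stated limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $(a,b,f)$, $I=(t_-,\infty)$ and $\Phi$ be as in Proposition \ref{prop_extension}. This is a global solution. Indeed, \eqref{equn_infinity} holds at $+\infty$ by Lemma \ref{lem_end}, a finite $t_-$ is a bolt or a nut, and if $t_-=-\infty$ then $I\times\Sigma$ is itself a complete shrinker. Since $f'\to\infty$ and $b'\to\hat b>0$, Theorem \ref{thm_ODE} gives $z\equiv1$. By Lemma \ref{lem_Kahler}, $t_-$ is finite.

If $t_-$ is a nut, then \eqref{equn_metric} is the cone over the Sasaki--Einstein metric. Its curvature is bounded near the vertex, because $\Phi$ maps that region locally isometrically into a compact subset of $M$. So the cone is flat, and $M$ is flat by analyticity. Then $\nabla^2f=g$ on $M$, and $(M,g)$ is the Euclidean space.

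Assume $t_-$ is a bolt of slope $k$. By Lemma \ref{lem_Kahler}, $k<n$ and $\hat g=F^{-2}\sigma^2+F^{-1}g^T$. By Lemma \ref{lem_bolt}, the Reeb flow is a free circle action of period $2\pi/k$, and $\Phi$ induces a local diffeomorphism from the associated line bundle $L$ to $M$. The pull-back of $g$ to $L$ is complete, and by the uniqueness in Lemma \ref{lem_Kahler} it is the K\"ahler shrinker of \cite{FIK}\cite{DW}\cite{Yang}. Hence $\Phi:L\to M$ is a Riemannian covering. For $T$ large, $\Phi$ is injective on $\{t>T\}$. The image of this set has infinite volume, so it contains a point outside the compact set $\Phi(\{t\leq T\})$. Such a point has exactly one preimage. Therefore $\Phi$ is an isometry.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_sphere}]
We use the description of homogeneous metrics on spheres in \cite{Ziller}. If $d$ is odd, the metric on $S^{d-1}$ is round, and the shrinker is Gaussian by \cite{KW1}. If $d=2n$ with $n$ odd, then $n\geq3$ and the metric is a Berger metric. Theorem \ref{thm_main} applies with $k=1$.
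\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ansatz}]
Extend the inclusion of $I\times\Sigma$ along the $t$-lines to a map $\Phi:\mathbb{R}\times\Sigma\to M$. At a finite endpoint $t_0$ of $I$, the image of $\Phi(t_0,\cdot)$ lies in the removed submanifolds. So this map is not an immersion, and $a(t_0)b(t_0)=0$. By Lemma \ref{lem_focal}, $t_0$ is a bolt or a nut. Infinite ends satisfy \eqref{equn_infinity}, so we have a global solution.

By Theorem \ref{thm_ODE}, the metric on $I\times\Sigma$ is Einstein, K\"ahler or a cylinder. In the K\"ahler case the complex structure is a bounded parallel tensor. It therefore extends as a parallel tensor across submanifolds of codimension at least two.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_unitary}]
By averaging we may assume that $f$ is invariant. Since $M$ is simply connected, the orbit space is an interval and there are no exceptional orbits, see for instance \cite{Donovan}. For $n\geq3$ the isotropy representation of a principal orbit is the sum of the inequivalent irreducible real representations $\mathbb{R}$ and $\mathbb{C}^{n-1}$. So the metric has the form \eqref{equn_metric} with $\Sigma=S^{2n-1}/\mathbb{Z}_k$, and Theorem \ref{thm_ansatz} applies. In the cylindrical case $k=1$, as $M$ is simply connected.

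In the remaining non-Einstein case we may assume $z\equiv1$. By Lemma \ref{lem_bolt} every bolt has slope $k$, and a nut requires $k=1$. By Lemma \ref{lem_Kahler} there are four possible pairs of ends, with at most one solution for each. A nut and an infinite end give the Gaussian soliton. A nut and a bolt give the Fubini--Study metric, which is Einstein. Two bolts give the Koiso--Cao soliton. A bolt and an infinite end give the Feldman--Ilmanen--Knopf soliton.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK1} S. Angenent, D. Knopf, {\it An example of neckpinching for Ricci flow on $S^{n+1}$}, Math. Res. Lett. 11 (2004).

\bibitem{AK2} S. Angenent, D. Knopf, {\it Ricci solitons, conical singularities, and nonuniqueness}, Geom. Funct. Anal. 32 (2022).

\bibitem{Appleton1} A. Appleton, {\it A family of non-collapsed steady Ricci solitons in even dimensions greater or equal to four}, arXiv:1708.00161.

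\bibitem{Appleton2} A. Appleton, {\it Eguchi--Hanson singularities in $U(2)$-invariant Ricci flow}, Peking Math. J. 6 (2023).

\bibitem{BB} L. B\'erard-Bergery, {\it Sur de nouvelles vari\'et\'es riemanniennes d'Einstein}, Publ. Inst. \'Elie Cartan, Nancy, 1982.

\bibitem{BW} T. Buttsworth, H. Wood, {\it A compact non-K\"ahler shrinking Ricci soliton}, arXiv:2611.20552.

\bibitem{Cao} H.-D. Cao, {\it Existence of gradient K\"ahler--Ricci solitons}, in Elliptic and Parabolic Methods in Geometry, A K Peters, 1996.

\bibitem{CZ} H.-D. Cao, D. Zhou, {\it On complete gradient shrinking Ricci solitons}, J. Differential Geom. 85 (2010).

\bibitem{CK} {\it Conformally K\"ahler Ricci shrinkers with isoparametric potential}, arXiv:2612.13147.

\bibitem{DHW} A. Dancer, S. Hall, M. Wang, {\it Cohomogeneity one shrinking Ricci solitons: an analytic and numerical study}, Asian J. Math. 17 (2013).

\bibitem{DW} A. Dancer, M. Wang, {\it On Ricci solitons of cohomogeneity one}, Ann. Global Anal. Geom. 39 (2011).

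\bibitem{DengWang} Y. Deng, G. Wang, {\it Rigidity of cohomogeneity one shrinking gradient Ricci solitons on $\mathbb{S}^4$ and $\mathbb{S}^2\times\mathbb{S}^2$}, arXiv:2612.16473.

\bibitem{Donovan} P. Donovan, {\it Cohomogeneity one 4-dimensional gradient Ricci solitons}, arXiv:2503.15033.

\bibitem{FIK} M. Feldman, T. Ilmanen, D. Knopf, {\it Rotationally symmetric shrinking and expanding gradient K\"ahler--Ricci solitons}, J. Differential Geom. 65 (2003).

\bibitem{Ivey} T. Ivey, {\it Local existence of Ricci solitons}, Manuscripta Math. 91 (1996).

\bibitem{Koiso} N. Koiso, {\it On rotationally symmetric Hamilton's equation for K\"ahler--Einstein metrics}, Adv. Stud. Pure Math. 18-I (1990).

\bibitem{K1} B. Kotschwar, {\it On rotationally invariant shrinking Ricci solitons}, Pacific J. Math. 236 (2008).

\bibitem{K2} B. Kotschwar, {\it K\"ahlerity of shrinking gradient Ricci solitons asymptotic to K\"ahler cones}, arXiv:1701.08486.

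\bibitem{KW1} B. Kotschwar, L. Wang, {\it Rigidity of asymptotically conical shrinking gradient Ricci solitons}, J. Differential Geom. 100 (2015).

\bibitem{KW2} B. Kotschwar, L. Wang, {\it Isometries of asymptotically conical shrinking Ricci solitons}, arXiv:1901.00044.

\bibitem{Li} G. Li, {\it On uniqueness of conformally compact Einstein metrics with homogeneous conformal infinity}, arXiv preprint, 2016.

\bibitem{MS} O. Munteanu, N. Sesum, {\it On gradient Ricci solitons}, J. Geom. Anal. 23 (2013).

\bibitem{PP} D. Page, C. Pope, {\it Inhomogeneous Einstein metrics on complex line bundles}, Classical Quantum Gravity 4 (1987).

\bibitem{Wink} M. Wink, {\it Cohomogeneity one Ricci solitons from Hopf fibrations}, Comm. Anal. Geom. 31 (2023).

\bibitem{Yang} B. Yang, {\it A characterization of noncompact Koiso-type solitons}, Internat. J. Math. 23 (2012).

\bibitem{Ziller} W. Ziller, {\it Homogeneous Einstein metrics on spheres and projective spaces}, Math. Ann. 259 (1982).

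\end{thebibliography}

\end{document}
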